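# Erdős's conjecture on perfect powers in arithmetic progressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a product of sufficiently many consecutive positive terms of a coprime arithmetic progression is never a perfect power. The bound on the number of terms is independent of the progression and of the exponent. We also prove Sander's conjecture on rational points of Erdős–Selfridge curves for every sufficiently large number of factors.

## 1. Introduction

Consider the equation
$$n(n+d)\cdots(n+(k-1)d)=y^\ell,\qquad d\ge1,\quad \gcd(n,d)=1,\quad \ell\ge2. \tag{1}$$
A conjecture attributed to Erdős asserts that (1) has no solution in positive integers once $k$ exceeds an absolute constant (see [BS2]).

Erdős and Selfridge [ES] settled the case $d=1$. Shorey and Tijdeman [ST] bounded $k$ in terms of $\ell$ and the number of prime factors of $d$. Győry, Hajdu and Pintér [GHP] excluded positive solutions for $4\le k\le34$. Granville deduced the conjecture from the $abc$ conjecture (see [BS2]). For large $k$ and unrestricted $n,d$, the best unconditional results are these:

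* Bennett and Siksek [BS2] excluded prime exponents $\ell>\exp(10^k)$.
* Pratt [P2], in November 2026, found all integer solutions with $\ell\le(\log\log k)^{1/5}$.

The range between these bounds was open. We treat all exponents.

**Theorem 1.** *There is an absolute constant $k_0$ such that (1) has no solution in positive integers with $k\ge k_0$. More precisely, every integer solution with $k\ge k_0$ and $y\ne0$ has $\ell=d=2$, and either $4\mid k$ and $n=1-k$, or $k$ is an odd square and $n=2-k$.*

**Corollary 2.** *For $k\ge k_0$ and $\ell\ge2$, a rational point with $y\neq0$ on $y^\ell=x(x+1)\cdots(x+k-1)$ must have $\ell=2$, $4\mid k$ and $x=(1-k)/2$.*

This is Sander's conjecture for large $k$. Earlier results [BS1, DP, P1, P2] required $\ell$ to be very large or very small in terms of $k$.

An integer is *$k$-smooth* if all its prime factors are at most $k$, and *$k$-rough* if they all exceed $k$.

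**Theorem 3.** *Let $k\ge k_0$. Suppose the left side of (1) is nonzero and equals $by^\ell$ with $b$ $k$-smooth. Then $d\le2$, and every term is $k$-smooth and has absolute value less than $1.1k$.*

These results follow from a structural theorem.

**Theorem 4.** *For each $C\ge0$ there is $B=B(C)$ with the following property. Let $k\ge B$, $\ell\ge2$, $d\ge1$ and $\gcd(n,d)=1$. Suppose that all but at most $Ck/\log k$ of the terms $n+id$, $0\le i<k$, are nonzero and equal to a $k$-smooth integer times an $\ell$-th power. Then $d\le B$ and $|n|\le Bk$.*

We do not compute $B$ or $k_0$, and the argument as written is ineffective. The stronger conjecture that (1) has no positive solution for any $k\ge4$ is not settled here.

**Method.** We aim to reach a situation where the estimates of Bennett, Martin, O'Bryant and Rechnitzer [BMOR] produce a prime term of the progression. Their relative error tends to zero, unlike that of Chebyshev-type bounds. They therefore detect primes in a window of length $k/10$ at height $O(Bk)$, however large $B$ is. Qualitatively, the prime number theorem for progressions would also serve; [BMOR] makes $k_0$ explicit in terms of $B$.

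The main work is Theorem 4. We first find a fixed short pattern of coefficients that recurs in very many subprogressions (§3). For bounded $\ell$, Faltings's theorem finishes the proof; this use of terms with a large common factor appears in Pratt's work [P1, P2].

For large $\ell$, the modular method produces many solutions of $S$-unit equations. Point counting shows that almost all of them are linear relations among three primes (§4). Additive combinatorics then forces the pattern to imitate a linear function (§5). A harmonic progression among the values of this function gives an equation $x^\ell+2^ry^\ell+z^\ell=0$, whose solutions are known (§§6–7).

## 2. Results used

**(A) Primes in progressions** [BMOR, Theorem 1.2]. For $q\ge3$ and $\gcd(a,q)=1$,
$$\Big|\theta(x;q,a)-\frac{x}{\varphi(q)}\Big|<\frac{x}{160\log x}\qquad(x\ge x_0(q)).$$
Here $x_0(q)=8\cdot10^9$ for $q\le10^5$, and $x_0(q)=\exp(0.03\sqrt q\log^3q)$ otherwise.

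**(B) Fermat equations** [DM, Ri]. If $\ell$ is an odd prime and $1\le r<\ell$, every solution of $x^\ell+2^ry^\ell+z^\ell=0$ in pairwise coprime nonzero integers has $|xyz|=1$.

**(C) Sparse subsets of progressions.** In a nonconstant arithmetic progression of length at most $L\ge2$, a subset with no three-term progression has $O(L/\log^3L)$ elements [KM]. The number of squares satisfies the same bound [BGP]. Both sources prove much more.

**(D) The modular method** ([Kr, Théorème 4], with modularity and the theorems of Mazur and Ribet; see [BS2, §2]). Let $E/\mathbb Q$ have full rational 2-torsion, conductor $N_E$ and minimal discriminant $\Delta_E$, and let $\ell\ge7$ be prime. Let $N'$ be $N_E$ divided by all primes $q\,\|\,N_E$ with $\ell\mid v_q(\Delta_E)$. If $\ell$ is large enough in terms of $N'$, there is an elliptic curve over $\mathbb Q$ with full rational 2-torsion and conductor $N'$.

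**(E) Linear forms in logarithms** [Ma, Yu]. Let $\xi=\pm q_1^{f_1}\cdots q_r^{f_r}\ne1$, with $q_j$ prime, $|f_j|\le F$ and $F\ge3$. Put $\Omega=(c r)^{c r}\prod_j\log(3q_j)$, where $c$ is a suitable absolute constant. Then, for every prime $q$,
$$\log|\xi-1|\ge-\Omega\log F,\qquad v_q(\xi-1)\le q\,\Omega\log F.$$

**(F) Point counting** ([PW]; see [BD, Theorems 1.2 and 1.3], after inverting coordinates). Consider a family of subsets of $(1,\infty)^r$ with empty interior, definable in the o-minimal structure $\mathbb R_{\exp}$ [Wi]. For $\eta>0$, the integer points in $[1,T]^r$ of any member lie on $O(T^\eta)$ algebraic hypersurfaces of degree $O(1)$. The constants depend only on the family and $\eta$.

**(G) Additive combinatorics.** Let $G\subset\mathbb Z^2$ be finite and let $\rho\ge2$. If $g_1+g_2=g_3+g_4$ has at least $|G|^3/\rho$ solutions in $G$, some $G_1\subset G$ satisfies $|G_1|\ge\rho^{-O(1)}|G|$ and $|G_1-G_1|\le\rho^{O(1)}|G_1|$ (Balog–Szemerédi–Gowers; see [TV]). If $|G-G|\le\rho|G|$, then for nonzero integers $a_j$,
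$$|a_1\cdot G+a_2\cdot G+a_3\cdot G|\le\rho^{\,7+12\sum_j\log_2(1+|a_j|)}|G|,$$
where $a\cdot G=\{ag:g\in G\}$ [Bu, Theorem 3]. The planar case follows from the integer case by a linear map that is injective on the sets concerned.

**(H) The large sieve** [Mo]. Suppose a set of $Z$ integers in $[0,L]$ has $Z(h,a)$ elements congruent to $a$ modulo $h$. Then
$$\sum_{h\le Q,\ h\text{ prime}}h\sum_{a\bmod h}\big(Z(h,a)-Z/h\big)^2\ll(L+Q^2)Z.$$

## 3. A recurring pattern

Fix $C$. It suffices to prove Theorem 4 for prime $\ell$. A *solution* will mean a quadruple $(n,d,k,\ell)$ with $\ell$ prime and $k$ large that satisfies the hypotheses on the progression in that theorem. Constants in this section may depend on $C$.

Write $T_i=n+id$. For $i$ in a set $I\subset[0,k)$ of size at least $k-Ck/\log k$, we have
$$T_i=\pm A_iz_i^\ell,$$
where $A_i\ge1$ is $k$-smooth and $z_i\ge1$ is $k$-rough. Since $\gcd(T_i,T_j)$ divides $i-j$, the $z_i$ are pairwise coprime.

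**Lemma 5.** *There is $C_1\ge1$ such that, for every $\Lambda\ge1$, all but $C_1k/\Lambda+O(k/\log k)$ indices lie in $I$ and satisfy $|\log(A_i/k)|\le\Lambda$.*

*Proof.* Let $A\le k$. The terms divisible by $A$, divided by $A$, form a progression of length at most $2k/A$. Those with $A_i=A$ become $\pm z_i^\ell$. If $\ell$ is odd, those of a given sign contain no three-term progression, by (B). So for every $\ell$, (C) gives
$$\#\{i\in I:A_i=A\}\ll\frac{k/A}{\log^3(2k/A)}.$$
Summing over dyadic ranges,
$$\sum_{i\in I,\ A_i\le k}\log(k/A_i)\ll\sum_{A\le k}\frac{k/A}{\log^2(2k/A)}\ll k. \tag{2}$$

Following Erdős, for each prime $p\le k$ delete an index $i_p\in I$ at which $v_p(T_i)$ is largest. Let $I'$ be what remains. For $i\in I'$ we have $v_p(A_i)\le v_p(i-i_p)$, so $\prod_{i\in I'}A_i$ divides $(k-1)!$. Hence
$$\sum_{i\in I'}\log(A_i/k)\le(k-|I'|)\log k\ll k.$$
With (2), this gives $\sum_{i\in I'}|\log(A_i/k)|\ll k$, and the lemma follows. ∎

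A *pattern* consists of an integer $N$, a set $J\subset\{0,\dots,N-1\}$, and nonzero integers $b_s$ for $s\in J$. For $M$ coprime to $d$, let $i(M)\in[0,M)$ be defined by $M\mid n+i(M)d$. The pattern *occurs at* $M\le k$ if, for every $s\in J$,
$$i=i(M)+sM\in I\qquad\text{and}\qquad T_i=Mb_sz_i^\ell. \tag{3}$$

**Proposition 6.** *There is $C_0\ge3$ with the following property. Let $0<\varepsilon<1/2$ and let $N_0$ be a positive integer. Every sequence of solutions with $k\to\infty$ has a subsequence along which one fixed pattern occurs at $\delta k$ or more values of $M$, for some fixed $\delta>0$. This pattern satisfies*
$$N\ge N_0,\qquad |J|\ge(1-\varepsilon)N,\qquad \#\{s\in J:|b_s|\le C_0N\}\ge N/2. \tag{4}$$

It is essential that $C_0$ does not depend on $\varepsilon$ or $N_0$.

*Proof.* Put $\Lambda_0=100C_1$, $C_0=e^{\Lambda_0}$ and $\Lambda=\Lambda_0/\varepsilon$. Let $R$ be a large constant and put $V=\prod_{p\le R}(1-1/p)$. In this proof, $o(1)$ refers to letting first $k\to\infty$ and then $R\to\infty$. By Mertens's theorem, $V\log R=e^{-\gamma}+o(1)$.

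Let $a_i$ be the $R$-smooth part of $|T_i|$, and put $M_i=A_i/a_i$ for $i\in I$. By periodicity, the number of indices with $a_i\le R$ is
$$k\prod_{p\le R,\ p\nmid d}\Big(1-\frac1p\Big)\sum_{a\le R,\ (a,d)=1}\frac1a+O_R(1)\ \ge\ kV\log R-O_R(1).$$
The inequality holds because the displayed sum is at least $\prod_{p\le R,\,p\mid d}(1-1/p)\sum_{a\le R}1/a$.

Let $\mathcal U$ be the set of $R$-rough integers in $[ke^{-\Lambda}/R,\ k/N_0]$, and put $N(M)=\lceil k/M\rceil$. Then
$$\Sigma:=\sum_{M\in\mathcal U}N(M)=(e^{-\gamma}+o(1))k>k/2.$$
The $R$-rough integers in $(k/N_0,e^\Lambda k]$ together divide at most $N_0(Ve^\Lambda k+O_R(1))=o(k)$ terms.

Call $i\in I$ *good* if $a_i\le R$, $|\log(A_i/k)|\le\Lambda$ and $M_i\le k/N_0$. Then $M_i\in\mathcal U$. Call a good index *very good* if also $A_i\le C_0k$. By Lemma 5, there are at least $\Sigma-\varepsilon k/100-o(k)$ good indices and at least $\Sigma-k/100-o(k)$ very good ones. Fix $R$ so that, for large $k$, these counts are at least $(1-\varepsilon/10)\Sigma$ and $9\Sigma/10$.

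Each $M\in\mathcal U$ equals $M_i$ for at most $N(M)$ indices. Give $M$ the weight $N(M)$. The $M$ with fewer than $(1-\varepsilon)N(M)$ good indices have total weight at most $\Sigma/10$. Those with fewer than $N(M)/2$ very good indices have total weight at most $\Sigma/5$. Since the weights are bounded, $\gg_{R,\Lambda}k$ values of $M$ remain.

For a remaining $M$, take $N=N(M)$. Let $J$ be the set of $s$ for which $i=i(M)+sM$ is good and $M_i=M$. Set $b_s=\pm a_i$, with the sign of $T_i$. Very good indices have $|b_s|\le C_0k/M\le C_0N$, so (4) holds. Only finitely many patterns can arise, and the pigeonhole principle finishes the proof. ∎

## 4. Unit equations with three large primes

This section is independent of §3.

**Lemma 7.** *For each $D$ there is $E_0(D)$ with the following property. Let $x_j>0$ and $e_j>E_0(D)$, for $j=1,2,3$, be real analytic functions of $t$ on an interval. Suppose each satisfies a nonzero polynomial relation with $t$ of degree at most $D$. If $\sum_j c_jx_j^{e_j}=0$ with nonzero real constants $c_j$, then the functions*
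$$\lambda_j=\frac{c_jx_j^{e_j}}{c_3x_3^{e_3}}\qquad(j=1,2)$$
*are constant.*

*Proof.* The field $F=\mathbb C(t,x_1,x_2,x_3,e_1,e_2,e_3)$ is the function field of a curve. Its genus, and the degrees of the $x_j$ as functions on it, are at most some $D_1=D_1(D)\ge1$. Take $E_0=8D_1^2$.

We have $1+\lambda_1+\lambda_2=0$. Suppose the $\lambda_j$ are nonconstant, and put $\omega_j=\lambda_j'/\lambda_j$. Differentiation gives
$$\lambda_1(\omega_1-\omega_2)=\omega_2\ne0. \tag{5}$$

Among the $\log x_j$, choose $y_1,\dots,y_r$ whose derivatives form a basis of the complex span of the $x_j'/x_j$. These are algebraically independent over $F$. Otherwise, by Ostrowski's theorem [Os], a nontrivial complex linear combination of them would lie in $F$. Its differential has only simple poles, so it would be constant, contradicting the choice of the $y_\nu$.

Write $\log x_j=\text{const}+\sum_\nu a_{j\nu}y_\nu$. For $j=1,2$,
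$$\log|\lambda_j|=f_{j0}+\sum_{\nu\ge1} f_{j\nu}y_\nu,\qquad f_{j0}\in F,\quad f_{j\nu}=e_ja_{j\nu}-e_3a_{3\nu}.$$
Thus $\omega_j\in F[y_1,\dots,y_r]$, and (5) gives $\lambda_j\in F(y_1,\dots,y_r)$.

Differentiation does not increase total degree in the $y_\nu$. Hence the logarithmic derivative of a nonzero rational function of the $y_\nu$ has degree at most zero. The coefficient of $y_\nu$ in $\omega_j$ is $f_{j\nu}'$, so $f_{j\nu}$ is constant for $\nu\ge1$. Therefore $\omega_j\in F$, and $\lambda_j\in F$ by (5).

Now take residues in $d\lambda_j/\lambda_j=df_{j0}+\sum_\nu f_{j\nu}\,dy_\nu$. At every place $v$ of $F$ we obtain
$$\operatorname{ord}_v\lambda_j=e_j\operatorname{ord}_vx_j-e_3\operatorname{ord}_vx_3\qquad(j=1,2). \tag{6}$$
Evaluating this identity at a point of the interval, we may regard the $e_j$ as real numbers exceeding $8D_1^2$.

By (6), $\lambda_1$ takes the values $0,-1,\infty$ at no more than $6D_1$ places. The Riemann–Hurwitz formula gives $\deg\lambda_1=\deg\lambda_2\le8D_1$.

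Choose a zero $v$ of $\lambda_1$ and a zero $v'$ of $\lambda_2$. Put $m_j=(\operatorname{ord}_vx_j,\operatorname{ord}_{v'}x_j)\in\mathbb Z^2$. Then
$$e_1m_1-e_3m_3=(\alpha,0),\qquad e_2m_2-e_3m_3=(0,\beta),\qquad1\le\alpha,\beta\le8D_1.$$
The first equation gives $e_1\det(m_1,m_3)=\alpha\operatorname{ord}_{v'}x_3$. The right side has absolute value less than $e_1$, so both sides vanish. The second equation likewise gives $\operatorname{ord}_vx_3=0$. Thus $m_3=0$ and $e_1m_1=(\alpha,0)$. This is impossible, since $0<\alpha<e_1$. ∎

**Lemma 8.** *There is an absolute constant $E_0$ such that, uniformly in nonzero integers $c_1,c_2,c_3$, the equation*
$$c_1p_1^{e_1}+c_2p_2^{e_2}+c_3p_3^{e_3}=0$$
*has $O(T^{1/2})$ solutions in distinct primes $p_j\le T$ and integers $E_0<e_j\le T$.*

*Proof.* We use a form of Pila's blocks [Pi]. Call a $C^1$ cell in $\mathbb R^6$ of dimension $w\le5$ a *$D$-cell* if any $w+1$ coordinates satisfy on it a nonzero polynomial relation of degree at most $D$.

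*Claim.* Given $\eta>0$ and a definable family of subsets of $(1,\infty)^6$ of dimension at most $w\le5$, there is $D$ such that the integer points in $[1,T]^6$ of each member $X$ are covered by $O(T^\eta)$ $D$-cells contained in $X$, uniformly in $X$.

For $w=0$ this is uniform finiteness. For $w>0$, apply (F) with exponent $\eta/40$ to each of the at most 20 projections onto $w+1$ coordinates. The integer points are then covered by $O(T^{\eta/2})$ sets $X\cap V$, where $V$ imposes a relation of bounded degree on every set of $w+1$ coordinates. The sets $X\cap V$ form a definable family. Cell decomposition splits them into boundedly many $C^1$ cells, again in definable families. The cells of dimension $w$ are of the required kind. To the others apply induction with exponent $\eta/2$. This proves the claim.

Apply the claim with $\eta=1/2$ to the family
$$X_{c,E}=\Big\{(x,e)\in(1,\infty)^6:\ e_j>E,\ \sum_j c_jx_j^{e_j}=0\Big\},$$
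with real parameters $c_j\ne0$ and $E$. The resulting $D$ is independent of the parameters. So we may take $E=E_0=E_0(D)$.

We show that $\lambda_1,\lambda_2$ are constant on any $D$-cell in $X_{c,E_0}$. A cell of dimension $w\geq1$ is a $C^1$ graph over a connected open set $U$ in $w$ of the coordinates, say $t_1,\dots,t_w$. For a dense set of values of $(t_2,\dots,t_w)$, the relations between these coordinates and each other coordinate specialize to nonzero polynomials. On the corresponding segments, all coordinates are algebraic functions of $t_1$, analytic outside a finite set. Lemma 7 gives $\partial\lambda_j/\partial t_1=0$ on a dense subset of $U$, hence on all of $U$. The same holds for the other variables.

By unique factorization, $\lambda_1$ and $\lambda_2$ determine a solution in distinct primes. So each cell contains at most one such solution. ∎

**Convention.** From here to the end of §5, $P$ is sufficiently large and $K$ denotes a quantity $\exp((\log\log P)^A)$. The constant $A$ may change at each occurrence. It depends only on the corresponding constants in the hypotheses and, in §5, on the pattern and $\delta$. Thus $K=P^{o(1)}$, and $K^{O(\log K)}$ is again of the form $K$.

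Call $u=(u_1,u_2,u_3)$ an *$abc$-triple* if its entries are pairwise coprime nonzero integers with sum zero.

**Proposition 9.** *Let $S$ be a set of primes with product at most $K$. There are a set $\mathcal C$ of at most $K$ triples of integers composed of primes in $S$, and a set $\mathcal E$ of at most $KP^{5/3}$ triples of primes, with the following property.*

*Let $(p_1,p_2,p_3)\notin\mathcal E$ be a triple of distinct primes in $(P,2P]$. Let $u$ be an $abc$-triple such that $p_1p_2p_3\mid u_1u_2u_3$ and all other prime factors of $u_1u_2u_3$ lie in $S$. Then, after reordering $u$, we have $u_j=c_jp_j$ with $c\in\mathcal C$.*

*Proof.* Put $h=\log\max|u_j|$. There are $O(\log K)$ primes involved, so $\Omega\le K$ in (E). Apply (E) to $\xi=-u_2/u_3$, for which $\xi-1=u_1/u_3$, and to its permutations. This gives
$$v_q(u_1u_2u_3)\le qK\log h,\qquad \log|u_j|\ge h-K\log h.$$
Summing the first bound with weights $\log q$ yields $h\le PK\log h$, so $h\le P^{3/2}$. Consequently all exponents are at most $P^2$, the exponents of primes in $S$ are at most $K$, and
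$$h\le\min_j\log|u_j|+K. \tag{7}$$

Let $c_j$ be the signed $S$-part of $u_j$. Then $\log|c_j|\le K$, and $c$ lies in a fixed set $\mathcal C$ of at most $K$ triples. We count the prime triples for which $u$ can fail to have the asserted form.

*Case 1: some $u_j$ is divisible by none of the three primes.* Then $h\le K$ by (7). After reordering, $u_3=c_3$ and $u_2$ is divisible by at most one of the three primes. There are at most $KP$ possibilities for $(u_2,u_3)$, and they determine the primes.

Otherwise, after reordering, $u_j=c_jp_j^{e_j}$ with $e_j\ge1$.

*Case 2: all $e_j>E_0$.* Lemma 8 with $T=P^2$ gives at most $KP$ triples.

*Case 3: some $e_j\le E_0$, but $e\ne(1,1,1)$.* By (7), all $e_j\le K$. Say $e_1\ge2$, and fix $c$, $e$ and $p_3$, in at most $KP$ ways. Then $(p_1,p_2)$ lies on a curve $Y^{e_2}=\alpha-\beta X^{e_1}$ with $X,Y>0$ and $\alpha\beta\ne0$. On this curve, $Y''$ vanishes only when
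$$(e_1-1)\alpha+\beta(1-e_1/e_2)X^{e_1}=0,$$
which happens at most once. The curve therefore consists of at most two strictly convex or concave arcs. By Jarník's theorem [Ja], such an arc has $O(P^{2/3})$ lattice points in a square of side $P$. This case contributes at most $KP^{5/3}$ triples. ∎

## 5. Rigidity for large exponents

We multiply triples coordinatewise. For a triple $x$ of nonzero rationals, let
$$\sigma(x)=\{q\text{ an odd prime}:\ v_q(x_1),v_q(x_2),v_q(x_3)\text{ are not all equal}\}.$$
This set is unchanged by scaling $x$. For an $abc$-triple $u$, it is the set of odd primes dividing $u_1u_2u_3$.

For any triple $\tau$, put $\partial\tau=(\tau_2-\tau_3,\ \tau_3-\tau_1,\ \tau_1-\tau_2)$. Then
$$\sum_j(\partial\tau)_j=\sum_j(\partial\tau)_j\tau_j=0. \tag{8}$$
For $\mathbf s=(s_1,s_2,s_3)\in J^3$, write $b_{\mathbf s}=(b_{s_1},b_{s_2},b_{s_3})$ and $\kappa+\mathbf s=(\kappa+s_1,\kappa+s_2,\kappa+s_3)$.

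**Proposition 10.** *Suppose a fixed pattern with $|J|\ge3$ occurs at $\delta k$ or more moduli, along a sequence of solutions with $k\to\infty$ and $\ell\to\infty$. Then there is $\kappa\in\mathbb Q$ such that $\kappa+s\ne0$ for all $s\in J$, and*
$$\sigma(\partial\mathbf s\cdot b_{\mathbf s})=\sigma\big(\partial\mathbf s\cdot(\kappa+\mathbf s)\big) \tag{9}$$
*for every triple $\mathbf s$ of distinct elements of $J$.*

The proof uses four lemmas. The first is the standard Serre–Mazur–Kraus argument.

**Lemma 11.** *Let $a$ be a triple of nonzero integers, and let the prime $\ell$ be sufficiently large in terms of $a$. Suppose $\sum_j a_jz_j^\ell=0$, where the $z_j$ are pairwise coprime and coprime to $2a_1a_2a_3$. Then some $abc$-triple $u$ has $\sigma(u)=\sigma(a)$.*

*Proof.* Divide $a$ by its gcd. The three summands are then pairwise coprime. The Frey curve
$$Y^2=X(X-a_1z_1^\ell)(X+a_2z_2^\ell)$$
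has discriminant $16(a_1a_2a_3)^2(z_1z_2z_3)^{2\ell}$, and is minimal and semistable at odd primes. For large $\ell$, the level in (D) is $N'=2^e\prod_{q\in\sigma(a)}q$ with $e\le8$.

So there is a curve $Y^2=\prod_j(X-r_j)$ of conductor $N'$ with $r_j\in\mathbb Q$. Let $u$ be an $abc$-triple proportional to $\partial r$. The $j$-invariant of this curve is
$$2^8(u_1^2+u_1u_2+u_2^2)^3/(u_1u_2u_3)^2.$$
The curve is semistable at odd primes. Hence an odd prime divides $N'$ exactly when it divides the denominator of the $j$-invariant, that is, exactly when it divides $u_1u_2u_3$. ∎

**Lemma 12.** *For arbitrarily large $P$ there is a set $\Gamma$ of $\gg_\delta P/\log P$ integer points $(t,p)$, with $0\le t<p$ and with distinct primes $p\in(P,2P]$, having the following property. For any three distinct points $(t_j,p_j)\in\Gamma$ and any $\mathbf s\in J^3$, the numbers*
$$\tau_j=t_j+s_jp_j$$
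*are distinct, and some $abc$-triple $u$ satisfies $\sigma(u)=\sigma\big(\partial\tau\cdot b_{\mathbf s}\cdot(p_1,p_2,p_3)\big)$.*

*Proof.* Choose finitely many disjoint intervals $(P,2P]$, with every $P$ as large as we wish and greater than $\max|b_s|$. Choose them so that the set $\mathcal P$ of their primes has $W=\sum_{p\in\mathcal P}1/p>16/\delta^2$. Then take a solution in the sequence with $k$ and $\ell$ sufficiently large in terms of $\mathcal P$ and the pattern.

Let $\mathcal M$ be the set of moduli at which the pattern occurs. Let $\omega(M)$ count the primes of $\mathcal P$ dividing $M$. Turán's variance calculation gives $\sum_{M\le k}(\omega(M)-W)^2\le kW+O_{\mathcal P}(1)$. By Cauchy–Schwarz,
$$\sum_{M\in\mathcal M}\omega(M)\ge\delta kW/2.$$
So for one of the intervals, there are at least $(\delta k/2)\sum_{P<p\le2P}1/p$ pairs $(m,p)$ with $mp\in\mathcal M$. Since $m\le k/P$, one value of $m$ is paired with $\gg_\delta P/\log P$ primes.

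For these primes write $i(mp)=i(m)+mt$, where $0\le t<p$. This defines $\Gamma$. With $n'=T_{i(m)}/m$, equation (3) reads
$$n'+\tau_jd=b_{s_j}p_jz_j^\ell,$$
where $z_j$ now denotes the $k$-rough base of the corresponding term. The primes $p_j$ distinguish the right sides, so the $\tau_j$ are distinct. By (8),
$$\sum_j(\partial\tau)_jb_{s_j}p_jz_j^\ell=0.$$
The coefficients are bounded in terms of $\mathcal P$ and the pattern, so Lemma 11 applies. ∎

Fix such a $\Gamma$ with $P$ large.

**Lemma 13.** *Let $\Delta\subset\Gamma$ have at least $P/K$ elements, and let $\mathbf s\in J^3$. There are triples $\alpha,c$ of nonzero integers of absolute value at most $K$ such that*
$$\sigma(c)=\sigma(\alpha\cdot b_{\mathbf s}), \tag{10}$$
*and at least $P^2/K$ triples of distinct points of $\Delta$ satisfy*
$$\partial\tau\text{ is proportional to }\alpha,\qquad\sum_j\alpha_j\tau_j=0,\qquad\sum_jc_jp_j=0. \tag{11}$$

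*Proof.* Put $Z=|\Delta|$ and $H=Z/\log^2P$. Each set $X_j=\{t+s_jp:(t,p)\in\Delta\}$ has $Z$ elements and lies in $[0,2NP]$. Note that $2NP<H^2$.

There are $\gg H^2/\log P$ pairs consisting of a prime $h\in(H,2H]$ and a class $a\bmod h$. A class containing at most two elements of $X_j$ contributes $\gg Z^2/H$ to the sum in (H). So there are only $O(H^3/Z)=O(H^2/\log^2P)$ such pairs.

Thus at least $P^2/K$ pairs $(h,a)$ admit three distinct points of $\Delta$ with $\tau_1\equiv\tau_2\equiv\tau_3\equiv a\pmod h$. Different pairs give different triples, since $0<|\tau_1-\tau_2|<H^2$. The integer triple $\alpha=\partial\tau/h$ has entries of size at most $K$, so one value of $\alpha$ occurs for at least $P^2/K$ triples. By (8), these satisfy the first two conditions in (11).

Let $S$ be the set of primes dividing $2\prod_j\alpha_jb_{s_j}$. For each of these triples, Lemma 12 gives an $abc$-triple $u$ with
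$$\sigma(u)=\sigma(\alpha\cdot b_{\mathbf s})\cup\{p_1,p_2,p_3\}.$$
Apply Proposition 9, discard $\mathcal E$, and take the most frequent $c\in\mathcal C$. This gives (10) and (11).

Finally, the $c_j$ are pairwise coprime. So $\sum_j c_jp_j=0$ has $O(P+P^2/\max|c_j|)$ solutions in our range, which forces $\max|c_j|\le K$. ∎

**Lemma 14.** *At least $P/K$ points of $\Gamma$ lie on a line $t=\kappa p+t_0$, where $\kappa\in\mathbb Q$ has numerator and denominator of size at most $K$.*

*Proof.* Fix distinct $s,s'\in J$, and put $G=\{(t+sp,p):(t,p)\in\Gamma\}$.

Apply Lemma 13 to $\Gamma$ and $(s,s,s)$. With $D_j=\operatorname{diag}(\alpha_j,c_j)$, the equation $D_1g_1+D_2g_2+D_3g_3=0$ has at least $P^2/K$ solutions in $G$. By Cauchy–Schwarz,
$$D_1(g_1-g_1')=D_2(g_2'-g_2)$$
has at least $P^3/K$ solutions. Since the $D_j$ are injective, a second application of Cauchy–Schwarz shows that $g_1+g_2=g_3+g_4$ has at least $P^3/K$ solutions. By (G), some $G_1\subset G$ has
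$$|G_1|\ge P/K,\qquad|G_1-G_1|\le K|G_1|.$$

Now apply Lemma 13 to the corresponding subset of $\Gamma$ and $(s,s,s')$. We obtain new $\alpha,c$ and at least $P^2/K$ triples $g_j=(x_j,p_j)\in G_1$ with
$$\alpha_1x_1+\alpha_2x_2+\alpha_3\big(x_3+(s'-s)p_3\big)=0,\qquad\sum_j c_jp_j=0.$$
Fix a $g_2$ occurring in at least $P/K$ of them. These triples have distinct values of $p_3$. The two equations give
$$\alpha_1c_1g_1+\alpha_3c_1g_3=(-c_1\alpha_2x_2,\ -\alpha_1c_2p_2)+p_3w,$$
where
$$w=\big(-c_1\alpha_3(s'-s),\ \alpha_3c_1-\alpha_1c_3\big)\ne0.$$
So $\alpha_1c_1\cdot G_1+\alpha_3c_1\cdot G_1$ contains a set $W$ of at least $P/K$ points on a line parallel to $w$.

Suppose $G_1$ meets $\nu$ lines parallel to $w$. By the second part of (G),
$$\nu|W|\le|G_1+W|\le|G_1+\alpha_1c_1\cdot G_1+\alpha_3c_1\cdot G_1|\le KP.$$
Hence $\nu\le K$, and one line contains at least $P/K$ points of $G_1$.

The corresponding points of $\Gamma$ are collinear and have distinct second coordinates. Their line therefore has the form $t=\kappa p+t_0$ with $\kappa$ rational. It contains at least $P/K$ lattice points in $[0,2P]^2$, which gives the bound on $\kappa$. ∎

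*Proof of Proposition 10.* Let $\Delta$ be the collinear set from Lemma 14, and let $\mathbf s$ have distinct entries. Apply Lemma 13 to any $\Delta'\subset\Delta$ with at least $P/K$ elements.

Here $\tau_j=(\kappa+s_j)p_j+t_0$ and $\sum_j\alpha_j=0$. So at least $P^2/K$ prime triples satisfy both
$$\sum_j\alpha_j(\kappa+s_j)p_j=0\qquad\text{and}\qquad\sum_jc_jp_j=0.$$
Both forms are nonzero. Two independent forms have only $O(P)$ common integer zeros in $(P,2P]^3$, so these forms are proportional. In particular $\kappa+s_j\ne0$, and (10) gives
$$\sigma\big(\alpha\cdot(\kappa+\mathbf s)\big)=\sigma(\alpha\cdot b_{\mathbf s}). \tag{12}$$

Let $q$ belong to either side of (9). Then $q\le K$. Let $q^e$ be the least power of $q$ exceeding $N$. Choose $\Delta'$ to be a most popular residue class of the points of $\Delta$ modulo $q^e$, so that $|\Delta'|\ge|\Delta|/q^{2e}\ge P/K$. For triples from $\Delta'$,
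$$\tau_i-\tau_j\equiv(s_i-s_j)p_1\pmod{q^e}.$$
Hence $v_q(\tau_i-\tau_j)=v_q(s_i-s_j)$ for $i\ne j$. It follows that $v_q(\alpha_j)-v_q((\partial\mathbf s)_j)$ is independent of $j$. By (12), $q$ belongs to both sides of (9). ∎

## 6. A harmonic progression

**Lemma 15.** *Given $C_0\ge3$, there are $0<\varepsilon\le1/10$ and $N_0\ge42$ with the following property. Suppose a pattern occurs in some solution and satisfies (4) and the conclusion of Proposition 10. Then $\sigma(\partial\mathbf s\cdot b_{\mathbf s})=\varnothing$ for some triple $\mathbf s$ of distinct elements of $J$.*

*Proof.* Write $\kappa=w_0/v$ in lowest terms with $v\ge1$, and put $w_s=w_0+vs$.

*Step 1: if $s\in J$ and a prime $q\ge5$ divides $w_s$, then $q\mid b_s$.* By (3), the $s'\in J$ with $q\mid b_{s'}$ lie in at most one class modulo $q$. Three classes contain at most $3(N/5+1)<|J|$ integers of $[0,N)$. So we can choose $s_2,s_3\in J$ with $q\nmid b_{s_2}b_{s_3}$ and with $s,s_2,s_3$ distinct modulo $q$.

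Since $q\nmid v$, we have $q\nmid w_{s_2}w_{s_3}$. Thus $q$ belongs to the right side of (9) for $\mathbf s=(s,s_2,s_3)$. It therefore belongs to the left side, which forces $q\mid b_s$.

*Step 2: bounding $v$ and $w_s$.* Let $J_0=\{s\in J:|b_s|\le C_0N\}$. By Step 1, for $s\in J_0$ the integer $w_s$ is $C_0N$-smooth and $\operatorname{rad}(w_s)\le6C_0N$.

For each prime $q\le C_0N$, delete an element of $J_0$ at which $v_q(w_s)$ is largest. If $N_0$ is large, the remaining set $J_1$ has at least $N/3$ elements. Each prime power $q^e$ divides $w_s$ for at most $N/q^e$ elements $s\in J_1$. Therefore
$$\sum_{s\in J_1}\log\frac{|w_s|}{\operatorname{rad}(w_s)}\le N\sum_q\frac{\log q}{q(q-1)}<N.$$
So at least $N/6$ values of $s$ satisfy $|w_s|\le C_2N$, where $C_2=6e^6C_0$. Two of them differ by at least $N/7$, so $v\le14C_2$. With $C_3=\lceil15C_2\rceil$, we get
$$v\le C_3,\qquad |w_s|\le C_3N\quad(0\le s<N).$$

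*Step 3: finding the triple.* Choose $Y\equiv1\pmod v$ with $4C_3<Y\le5C_3$, and put
$$h_1=Y(Y+v),\qquad h_2=Y^2-v^2,\qquad h_3=Y(Y-v).$$
These are distinct positive integers congruent to $1$ modulo $v$, and $1/h_1+1/h_3=2/h_2$.

At least $N/(3Y^2)-2$ integers $s\in[N/3,2N/3]$ satisfy $Y^2\mid w_s$ and $w_s\ne0$. For each, put $g=w_s/Y^2$. Since $gh_j\equiv w_0\pmod v$, there are distinct integers $s_j$ with $w_{s_j}=gh_j$. Moreover,
$$|s_j-s|=|g|\,|h_j-Y^2|/v\le|w_s|/Y<N/4,$$
so $0\le s_j<N$.

Each map $s\mapsto s_j$ is injective, so at most $3\varepsilon N$ of these triples fail to lie in $J^3$. Take $\varepsilon=1/(300C_3^2)$. For large $N_0$ we have $3\varepsilon N<N/(75C_3^2)-2$, so some triple $\mathbf s$ lies in $J^3$.

For this triple, $\partial\mathbf s\cdot(\kappa+\mathbf s)$ is proportional to
$$\Big(\frac1{h_3}-\frac1{h_2},\ \frac1{h_1}-\frac1{h_3},\ \frac1{h_2}-\frac1{h_1}\Big),$$
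and hence to $(1,-2,1)$. Now apply (9). ∎

## 7. Proofs of the main results

**Proof of Theorem 4.** Suppose the theorem fails. Then there is a sequence of solutions with $k\to\infty$ and $\max(d,|n|/k)\to\infty$.

Take $C_0$ from Proposition 6, and then $\varepsilon$ and $N_0$ from Lemma 15. Pass to a subsequence with a fixed pattern as in Proposition 6. We may also assume that either $\ell$ is constant or $\ell\to\infty$. For each solution choose a modulus $M$ at which the pattern occurs. We claim that, far enough along the sequence, $z_i=1$ in (3) for at least two elements of $J$.

*Suppose $\ell$ is constant.* Fix five elements $s_j\in J$. Consider the curve in $\mathbb P^4$ defined by requiring $(b_{s_j}X_j^\ell)_j$ to lie in the span of $(1,\dots,1)$ and $(s_j)_j$. It is cut out by three diagonal equations. All $3\times3$ minors of their coefficient matrix are nonzero, and at most one coordinate vanishes at any point. So it is a smooth complete intersection, of genus $1+\ell^3(3\ell-5)/2\ge5$.

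By Faltings's theorem [Fa], it has finitely many rational points. By (3), the five corresponding numbers $z_i$ are coprime coordinates of such a point, so they are bounded. Being $k$-rough, they equal $1$ for large $k$.

*Suppose $\ell\to\infty$.* Proposition 10 and Lemma 15 give a fixed triple $\mathbf s$ with $\sigma(\partial\mathbf s\cdot b_{\mathbf s})=\varnothing$. Let $i_j=i(M)+s_jM$. By (3) and (8), after removing a common factor,
$$\pm2^{r_1}z_{i_1}^\ell\pm2^{r_2}z_{i_2}^\ell\pm2^{r_3}z_{i_3}^\ell=0,$$
where the $r_j\ge0$ are fixed and $\min r_j=0$. The $z_{i_j}$ are odd, so exactly two of the $r_j$ vanish. For large $\ell$, (B) gives $z_{i_1}=z_{i_2}=z_{i_3}=1$. This proves the claim.

Subtracting (3) for two such elements $s,s'$ gives $(s-s')d=b_s-b_{s'}$. With $B'=\max_{s\in J}|b_s|$, we obtain $d\le2B'$ and $|n|\le MB'+kd\le3B'k$. This contradicts the choice of the sequence. ∎

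**Proof of Theorem 3.** A prime exceeding $k$ divides at most one term, so Theorem 4 applies with $C=0$. Put $B=B(0)$ and $X=\max|T_i|$. For large $k$ we have $X\le2Bk<k^2$. Thus every $z_i=1$, and all terms are $k$-smooth.

Suppose $X\ge1.1k$. Every integer in $(X-k/10,X]$ congruent to $X$ modulo $d$ is the absolute value of a term. Put $q=4d\le4B$, and choose $a\equiv X\pmod d$ coprime to $q$. If $k\ge x_0(q)$, then (A) gives
$$\theta(X;q,a)-\theta(X-k/10;q,a)\ \ge\ \frac{k}{10\varphi(q)}-\frac{X}{80\log k}\ \ge\ \frac k{40}\Big(\frac1B-\frac B{\log k}\Big).$$
This is positive once $\log k>B^2$. Then some $|T_i|$ is a prime exceeding $k$, a contradiction.

Hence $X<1.1k$. Since $(k-1)d\le2X$, we get $d\le2$. ∎

**Proof of Theorem 1.** Apply Theorem 3; the deduction is similar to that in [P2].

If $d=1$, the terms have the same sign. Their absolute values are $k$ consecutive integers, the largest being some $X<1.1k$. A prime in $(X/2,X]$ then divides the product exactly once, which is impossible.

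If $d=2$, the terms are the odd integers from $-a$ to $a'$, where $a+a'=2k-2$ and $0.8k<a,a'<1.1k$. In particular $n<0$, which proves the first assertion. A prime in $(0.4k,0.8k]$ divides the product exactly twice, so $\ell=2$.

The product of the odd integers in $(\min(a,a'),\max(a,a')]$ must then be a square. It cannot have two or three factors, since these would be pairwise coprime and hence all squares. It cannot have four or more, since a product of four or more positive terms of a coprime progression with prime difference is never a square [SS].

So either $a=a'=k-1$, or $\{a,a'\}=\{k-2,k\}$ and $k$ is an odd square. The number $(a+1)/2$ of negative terms must be even. This gives $4\mid k$ in the first case and $a=k-2$ in the second. ∎

**Proof of Corollary 2.** Write $x=n/d$ in lowest terms. The fraction $\prod_i(n+id)/d^k$ is in lowest terms, so its numerator and denominator are both $\ell$-th powers. Theorem 1 gives $\ell=d=2$. Then $k$ is even, which leaves only the first family. ∎
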